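\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\al}{\alpha}

\title{The cyclic open-closed map is a morphism of TEP-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed symplectic manifold we construct a bulk-deformed Fukaya category and a cyclic open-closed map from its negative cyclic homology to quantum cohomology. We prove that this map respects the connections in the bulk directions, the connection in the equivariant parameter, and the higher residue pairing. This was conjectured by Hugtenburg. No regularity, monotonicity or semipositivity is assumed. The main tool is a perturbation scheme which respects cyclic symmetry and forgetful maps, and which treats all energies at once.
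\end{abstract}

\section{Introduction}
Homological mirror symmetry is expected to imply its enumerative counterpart \cite{Kon}. On the symplectic side, this asks for a way to read off Gromov--Witten invariants from the Fukaya category. The approach of Barannikov \cite{Bar} and Ganatra--Perutz--Sheridan \cite{GPS} passes through negative cyclic homology, which carries a flat connection and a pairing. Outside the Calabi--Yau case one also needs the connection in the equivariant parameter $u$, see \cite{KKP}. Quantum cohomology has the same three structures, and the approach depends on knowing that the cyclic open-closed map matches them.

\subsection{Cyclic open-closed map}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n$. Let $\Lambda$ be the Novikov field over $\mathbb C$, and let $R=\Lambda[[t_1,\dots,t_m]]$ be the ring of formal functions on $H^*(X)$. A \emph{pre-TEP-structure} is an $R[[u]]$-module with a flat connection in the directions $t_i$ (T) and $u$ (E), having poles of order at most one and two respectively, and a covariantly constant sesquilinear pairing (P). It is a \emph{TEP-structure} if it is free of finite rank and the pairing is non-degenerate. In both cases a morphism is a module map which respects connection and pairing.

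\begin{conj}[{Hugtenburg \cite[Conjecture 1.6]{Hug}}]\label{conj}
There is a cyclic open-closed map $HC^-_*(Fuk^t(X))\to QH^*(X;R)[[u]]$, defined on the bulk-deformed Fukaya category, which is a morphism of TEP-structures.
\end{conj}

Hugtenburg \cite[Theorem 1.7]{Hug} proves parts T and E for the Fukaya algebra of one Lagrangian. He works under regularity assumptions like those of \cite{ST}, which he verifies for homogeneous pairs $(X,L)$. Ganatra \cite{Ga} constructs the map in the exact and monotone settings. Pomerleano--Seidel \cite{PS} compare connections for the deformation given by a smooth anticanonical divisor. Ganatra--Sheridan \cite{GS} prove T and P for the big relative Fukaya category. There $X$ is semipositive and the Lagrangians are exact in the complement of a system of divisors.

For arbitrary $X$, Abouzaid--Fukaya--Oh--Ohta--Ono \cite{AFOOO} develop the open-closed map on Hochschild homology. Hirschi--Hugtenburg \cite{HH} attach an open-closed field theory to a single Lagrangian, and note that this removes the regularity assumptions of \cite{Hug}. They leave the whole Fukaya category for future work.

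We prove all three parts of the conjecture, for arbitrary $X$ and any set of objects.

\begin{thm}\label{main}
Let $X$ be any closed symplectic manifold. There is a curved $R$-linear $A_\infty$-category $Fuk^t(X)$ (Definition \ref{fuk}), whose objects are relatively spin Lagrangian branes with weak bounding cochains at $t=0$ and whose morphism spaces are Floer complexes. There is also a map
\[
\OC^-:HC^-_*(Fuk^t(X))\to QH^*(X;R)[[u]]
\]
such that
\begin{enumerate}
\item[(T)] $\OC^-\circ u\nabla_{\partial_{t_i}}=u\nabla_{\partial_{t_i}}\circ\OC^-$ for all $i$;
\item[(E)] $\OC^-\circ u^2\nabla_{\partial_u}=u^2\nabla_{\partial_u}\circ\OC^-$;
\item[(P)] $(\OC^-\al,\OC^-\al')_X=\varepsilon_n\langle\al,\al'\rangle_{res}$.
\end{enumerate}
The same holds for every full subcategory.
\end{thm}

Here $(\cdot,\cdot)_X$ is the sesquilinear Poincar\'e pairing. The sign $\varepsilon_n$ is the universal sign in the Cardy relation, which is $(-1)^{n(n+1)/2}$ in the conventions of \cite{GS}. We absorb it into the polarisation of quantum cohomology. The objects may become obstructed for $t\neq0$. The proof also gives \cite[Theorem 1.7]{Hug} in its original de Rham form without the regularity assumptions, see Remark \ref{deRham}.

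\begin{rem}
Conjecture \ref{conj} does not fix a model of the Fukaya category. Ours uses Hamiltonian perturbations as in \cite{Sei}, bounding cochains as in \cite{FOOO}, and bulk points as in \cite{GS}. The theorem holds for every choice of auxiliary data. We do not prove that the category is independent of these choices, and we do not compare it with the model of \cite{AFOOO}.
\end{rem}

\subsection{Image of the cyclic open-closed map}
Let $Fuk(X)$ be the specialisation to $t=0$, and let $Fuk(X)_w$ be its full subcategory of objects with potential $w$.

\begin{cor}\label{iso}
If $\OC:HH_*(\mathcal A)\to QH^*(X;\Lambda)$ is an isomorphism for a full subcategory $\mathcal A\subset Fuk(X)$, then $\OC^-$ is an isomorphism of TEP-structures for the corresponding subcategory of $Fuk^t(X)$.
\end{cor}

At $t=0$ the quantum connection splits uniquely into summands $QH^*(X)[[u]]_w$ lifting the generalised eigenspaces of $c_1\star$, see \cite[\S2.1]{Hug}. For monotone $X$, the next statement is deduced in \cite{Hug} from Conjecture \ref{conj} and Hodge--de Rham degeneration.

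\begin{cor}\label{eigen}
For every closed $X$ we have $\OC^-(HC^-_*(Fuk(X)_w))\subset QH^*(X)[[u]]_w$. Moreover, Theorem \ref{main} holds for the orthogonal direct sum $\bigoplus_wHC^-_*(Fuk^t(X)_w)$.
\end{cor}

\subsection{Outline of the paper}
Section \ref{alg} recalls the two pre-TEP-structures. Section \ref{oc} lists the properties of moduli spaces that we need and deduces Theorem \ref{main}. For T and E we adapt the horocycle argument of \cite{Hug}, whose T part is credited there to Ganatra--Perutz--Sheridan. For P we use the degenerations of annuli behind the Cardy relation \cite{Ab,GS}. In both cases we replace a constraint on the domain by a closed one-form, and no terms of higher order in $u$ are needed.

Section \ref{analysis} constructs the perturbations. We average over continuous families as in \cite{Fu}, and mark points by local transversals as in \cite{FO}. Our labels play the role of the quasi-components of \cite{FOOOK}. For other perturbations which leave constant components untouched, see \cite{ES}. Our perturbations are given by explicit cut-offs and have a fixed size, so no homotopy limit over energy levels is needed. Section \ref{app} proves the corollaries.

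\section{TEP-structures on quantum cohomology and cyclic homology}\label{alg}
Choose closed forms $\nu_i$ representing a homogeneous basis of $H^*(X)$. Set $|t_i|=2-|\nu_i|$ and $\gamma=\sum t_i\nu_i$. We adjoin an invertible variable $e$ of degree $2$ to record Chern numbers and Maslov indices. The Euler field is $E=e\partial_e+\frac12\sum|t_i|t_i\partial_{t_i}$. Fix a background class $w_{\mathfrak s}\in H^2(X;\mathbb Z/2)$.

\subsection{Quantum cohomology}
Let $\star$ be the quantum product with bulk $\gamma$, in which a class $\beta$ has weight $(-1)^{w_{\mathfrak s}(\beta)}Q^{\omega(\beta)}e^{c_1(\beta)}$. Let $Gr$ be the total degree minus $n$, with $|u|=2$. The quantum connection is
\begin{equation}\label{qconn}
\nabla_{\partial_{t_i}}=\partial_{t_i}-u^{-1}\nu_i\star,\qquad
\nabla_{e\partial_e}=e\partial_e-u^{-1}c_1\star,\qquad
\nabla_{\partial_u}=\frac{Gr}{2u}-\frac{\nabla_E}{u}.
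\end{equation}
Setting $e=1$ gives the quantum TEP-structure.

\subsection{Cyclic homology}
We use the conventions of \cite[\S3]{Hug}. For a strictly unital curved $A_\infty$-category, $CC_*$ is the normalised Hochschild complex, completed $t$-adically, and $CC^-_*=(CC_*[[u]],b+uB)$. Chains are written $\al=\al_0[\al_1|\dots|\al_k]$. A Hochschild cochain $\psi$ acts by the Lie derivative $\mathcal L_\psi$ and by $i\{\psi\}=b^{1,1}(\psi)+uB^{1,1}(\psi)$, where
\[
b^{1,1}(\psi)\al=\sum\pm\,\m(\dots,\psi(\dots),\dots,\al_0,\dots)[\dots].
\]
Both $B$ and $B^{1,1}(\psi)$ take values in chains $1[\dots]$ of positive length. Getzler's Cartan formula \cite{Ge} reads
\begin{equation}\label{cartan}
[i\{\psi\},b+uB]=u\mathcal L_\psi+i\{[\m,\psi]\}.
\end{equation}
For an even derivation $v$, the Getzler--Gauss--Manin connection is $\nabla_v=v-u^{-1}i\{v(\m)\}$. If the category is $\mathbb Z$-graded after adjoining $e$, the last formula of \eqref{qconn}, with $Gr$ the degree of a cyclic chain, defines $\nabla_{\partial_u}$. At $e=1$ it is homotopic to the canonical connection \cite[\S3.2]{Hug}
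\begin{equation}\label{can}
\partial_u+\frac{\Gamma}{2u}+\frac{i\{\m'\}}{2u^2},\qquad \m'=\sum_k(2-k)\m_k,\quad\Gamma=-\text{length}.
\end{equation}

If the morphism spaces have finite rank, the higher residue pairing \cite{Shk,She} is the sesquilinear extension of
\begin{equation}\label{res}
\langle\al,\al'\rangle_{res}=\sum\pm\operatorname{str}\Big(x\mapsto\m\big(\al^{(1)},\m(\al^{(2)},x,\al'^{(1)}),\al'^{(2)}\big)\Big).
\end{equation}
The sum runs over all ways of cutting each cyclic word into two arcs, with $\al_0$ in $\al^{(1)}$ and $\al'_0$ in $\al'^{(1)}$. For a category without strict units, one adjoins units and restricts to the subcomplex of words containing an original morphism.

\subsection{Signs}
Our identities are multilinear. After adjoining odd constants we may therefore assume that boundary inputs are odd, and that interior inputs and derivations are even. A boundary input and the tangent line to its position then form an even pair, so marked points contribute no signs. Determinant lines are oriented by the relative spin structures \cite{FOOO,Sei,WW}. The sign of a boundary stratum comes from linear gluing and is unaffected by perturbations. We take these signs from the unperturbed situations in the references.

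\section{Cyclic open-closed map respects connections and pairings}\label{oc}
\subsection{Moduli spaces}\label{moduli}
A \emph{brane} is a closed oriented Lagrangian with a relative spin structure for $w_{\mathfrak s}$ and a rank one $U(\Lambda)$-local system. For each ordered pair of branes, choose a Hamiltonian $H_\tau$, $\tau\in[0,1]$, which vanishes near $\tau=0,1$ and has non-degenerate chords.

Domains carry two sorts of marked points. Punctures and \emph{fixed} interior points may influence the equation. \emph{Free} points, in the interior or on the boundary, never do. Every boundary circle carries a puncture or a free point. A \emph{type} is one of the following, with the boundary labelled by branes. The \emph{bulk points} are $l\geq0$ fixed points.
\begin{itemize}
\item[(D)] Discs with no punctures and no fixed points.
\item[(S)] Spheres with bulk points and two more fixed points, the root and $w_1$.
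\item[(F)] Discs with bulk points, one output puncture and $d$ input punctures, where $d+l\geq1$.
\item[(C)] Discs with bulk points, input punctures and one more fixed point $w_1$.
\item[(A)] Annuli with bulk points and input punctures.
\item[(C$'$)] A domain of type (C) whose $w_1$ is joined to the root of a domain of type (S), and a parameter $s\in[0,1]$.
\item[(A$'$)] Two domains of type (C) joined at their points $w_1$, and a parameter $s\in[0,1]$.
\end{itemize}

The \emph{stabilisation} of a nodal domain forgets the free points and contracts unstable components. We keep, however, a disc whose only special point is interior, and call it \emph{rotating}. We also keep \emph{bare} annuli, those with no punctures or bulk points. A component is \emph{rigid} if it survives and has finite automorphism group. The two halves in (C$'$) and (A$'$) are stabilised as disjoint curves, an unstable sphere becoming a point.

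As in \cite[\S9]{Sei}, choose consistent strip-like ends and Hamiltonian-valued one-forms $K$ on the stabilised domains. Each boundary node of a stabilised domain is a break along a chord. The breaks going around an annulus all point the same way. We impose the following conditions.
\begin{itemize}
\item The data are invariant under permuting bulk points and, except in type (F), under cyclically relabelling punctures.
\item $K=H_\tau d\tau$ on ends and strips. It vanishes near the boundary, in types (D) and (S), and on rotating discs, apart from the next case.
\item On a bare annulus, $K$ is a rotation-invariant reparametrisation of $H_\tau d\tau$. When the annulus degenerates to two discs, $K$ is supported on one of them. In the corresponding type (A$'$) we multiply it by $1-s$.
\item In (C$'$) and (A$'$), the data at $s=0$ are those of the joined domain, which has type (C) or (A). At $s=1$ they are those of the two halves.
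\end{itemize}
No transversality is demanded, so these are contractible choices, which can be made inductively and equivariantly.

Choose diffeomorphisms $g_\zeta$ of $X$, for $\zeta\in[-1,1]^N$, such that $g_0=\mathrm{id}$ and $\zeta\mapsto g_\zeta(x)$ is a submersion for every $x$. In (A$'$) the matching condition for the two maps is $f(w_1)=g_{s\zeta}(f'(w_1))$, and $\zeta$ is integrated against a bump form of mass one.

Near a nodal curve we use as coordinates the lengths $T_a\leq\infty$ of the necks, the twisting angles $\theta_a$ of the interior necks, and further variables. A continuous function is \emph{admissible} if all its derivatives are bounded, and each derivative involving $T_a$ or $\theta_a$ decays exponentially in $T_a$. Admissible functions are smooth in the coordinates $1/\log T_a$ at boundary necks and $e^{i\theta_a}/\log T_a$ at interior necks. We use this smooth structure.

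\begin{prop}\label{package}
For every type, choice of chords, homotopy class and set of free points, there is a perturbed moduli space $\MM$ of stable maps $f$, with an integral $\int_\MM$, having the following properties.
\begin{enumerate}
\item The integral is defined by a partition of unity and local charts which are oriented orbifolds with corners, with coordinates as above. Evaluation maps and moduli of the domain are admissible. Stokes' formula holds.
\item For each type and each $C$, only finitely many classes with $\int f^*\omega\leq C$ occur.
\item Evaluation at any one free boundary point in type (D), and at the root in type (S), is a submersion on every stratum. Apart from $s=0,1$, the faces of $\MM$ are the fibre products with spaces of type (D) and the spaces of curves broken along a chord. Integrals over faces and corners are the corresponding iterated integrals.
\item The integrals have the symmetries imposed on $K$. Forgetting a free point, when the result is stable, corresponds to integration over the domain or over a boundary arc. Constant discs of type (D) and constant strips are unperturbed.
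\item The face $s=0$ of (C$'$), respectively (A$'$), is the space of curves of type (C), respectively (A), with a chosen interior node of the corresponding kind. The face $s=1$ is cut out of the product of the spaces of the two halves by the matching condition.
\end{enumerate}
The spaces of type (S) compute the genus zero Gromov--Witten invariants.
\end{prop}

The proof is given in Section \ref{analysis}.

\subsection{Fukaya category}\label{category}
Let $\theta$ be a connection form of fibre integral one on the circle bundle of $\det TX$. Then $d\theta=-c$, where $c$ represents $c_1$. The orientation of a brane $L$ defines a section over $L$. Let $a_L$ be the pull-back of $\theta$ by this section, so that $da_L=-c|_L$. Lift each chord $x$ to a path between the two sections. This gives $x$ an integer degree. Let $r(x)$ be the integral of $\theta$ along the lift, directed as the boundary of a disc with input $x$. By Stokes' theorem, as in \cite[Appendix A]{Hug}, the Maslov index of a disc relative to these lifts satisfies
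\begin{equation}\label{maslov}
\tfrac12\mu(f)=\int f^*c+\int_\partial f^*a_L+\sum_{\text{inputs}}r(x)-\sum_{\text{outputs}}r(x).
\end{equation}

Equip each brane with an odd form $\bb_L$ whose coefficients have positive valuation. We give it degree one by inserting powers of $e$. From now on every integral includes the following: the weight $Q^{\int f^*\omega}e^{\mu(f)/2}$ times the holonomy; insertions of $\gamma$ at $l$ bulk points, with factor $1/l!$; and any number of insertions of $\bb_L$ at free boundary points. The sums converge by Proposition \ref{package}(2).

Let $CF(L,L')$ be the free module on the chords. Define an auxiliary category $\mathcal B$ by
\[
\mathcal B(L,L)=\Omega^*(L)\widehat\otimes R\ \oplus\ CF(L,L),\qquad \mathcal B(L,L')=CF(L,L')\ \text{ for distinct objects}.
\]
Forms are inserted at free boundary points, and chords at punctures. The operation $\m$ is the sum of the de Rham differential, the push-forward along evaluation at one more free point in type (D), and the integrals of type (F), which have a chord as output. Properties (1) and (3) give the $A_\infty$-relations. Property (4) shows that the constant functions $1_L$ are strict units, as in \cite{ST}. With $e$ adjoined, $\mathcal B$ is $\mathbb Z$-graded.

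Type (D) alone defines the Fukaya algebra of $L$. As usual, $\bb_L$ is a \emph{weak bounding cochain} with potential $w$ if the curvature of this algebra is $w\cdot1_L$.

\begin{defi}\label{fuk}
The objects of $Fuk^t(X)$ are branes with weak bounding cochains, and its morphism spaces are $CF(L,L')$. Together with the units $1_L$ these span a subcategory of $\mathcal B$, which gives the operations. The curvature is $w\cdot1_L$ plus an element of $CF(L,L)$ vanishing at $t=0$.
\end{defi}

Thus $CC^-_*(Fuk^t(X))$ is a subcomplex of $CC^-_*(\mathcal B)$ preserved by the connections. We prove all identities on the larger complex.

\subsection{The cyclic open-closed map}
For a form $\eta$ on $X$, let $\phi_\eta(\al)$ be the integral of type (C) with $\eta$ inserted at $w_1$ and the letters $\al_j$ at boundary points or punctures $z_j$. Write $F\simeq F'$ if two functionals differ by one of the form $G\circ(b+uB)$.

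A functional defined by an integral which does not single out $z_0$ vanishes on chains $1[\dots]$ of positive length. Indeed, the integrand is pulled back along the map forgetting $z_0$, which has one-dimensional fibres. In particular
\begin{equation}\label{killB}
\phi_\eta\circ B=\phi_\eta\circ B^{1,1}(\psi)=0.
\end{equation}
Stokes' formula and cyclic symmetry give $\phi_\eta\circ b=\pm\phi_{d\eta}$. Hence $\phi_\eta$ is a cocycle for closed $\eta$, and $\phi_\eta\simeq0$ for exact $\eta$. We define the $u$-linear chain map $\OC^-$ by
\[
\int_X\nu_i\wedge\OC^-(\al)=\phi_{\nu_i}(\al)\quad\text{for all }i.
\]
By the dimension formula it has degree $n$, so it commutes with $Gr$.

\subsection{Angle forms}
We define a function $\varphi$ with values in $\mathbb R/\mathbb Z$, a divisor $D$ and a corner $Z$ in two situations. Points of $D$ and $Z$ are curves together with a choice of the nodes in question. Boundary nodes include breaks.

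\emph{Type (C), with a chosen second interior point $w_2$.} Identify the domain with the unit disc so that $w_2=-w_1>0$, and write $z_0=e^{2\pi i\varphi}$. In $D$, an interior node separates $w_1$ and $w_2$ from the boundary. In $Z$, two boundary nodes divide the curve into a chain of three parts, containing $w_1$, $z_0$ and $w_2$ in this order. We require that the part containing $w_2$ precedes $z_0$ among the inputs of the middle part. This places $z_0$ on one of the two half circles, and we let $\varphi_0$ be its midpoint. The level set $\varphi=\varphi_0$ is the horocyclic locus of \cite{Hug}.

\emph{Type (A), with points $z_0,z_0'$ on the two boundary circles.} Let $2\pi\varphi$ be the angle between them, and let $\varphi_0=\frac12$. In $D$, an interior node separates the two circles. In $Z$, two breaks cut the annulus into two discs, one containing $z_0$ and the other $z_0'$.

In both cases put $\sigma=\kappa(\varphi)d\varphi$, where $\kappa$ has integral one and small support around $\varphi_0$.

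\begin{lem}\label{stokes}
For a smooth form $\Xi$ we have
\[
\int_\MM d(\sigma\wedge\Xi)=\int_{\partial\MM}\sigma\wedge\Xi\ \pm\int_D\Xi\ \pm\int_Z\Xi.
\]
The signs are determined by orienting $D$ and $Z$ as ends of a level set of $\varphi$. The form $\sigma$ vanishes on the faces where a boundary node separates $w_1$ from $w_2$, or cuts across the annulus.
\end{lem}

\begin{proof}
The statement is local. On the faces just mentioned, away from $Z$, the limits of $\varphi$ lie outside the support of $\kappa$. So $\sigma$ is smooth away from $D$ and $Z$.

Near $D$, we have $2\pi\varphi=\pm\sum\theta_a$ up to an admissible function, summing over the separating interior nodes. Thus $\sigma$ is smooth on the real blow-up of these divisors, and has integral $\pm1$ on the new boundary circles. Stokes' formula on the blow-up gives the term $\int_D\Xi$.

Near $Z$, write the domain as a flat strip or annulus of width one. In type (C), put $w_1,w_2$ on the central line and let $S_1,S_2$ be their horizontal distances from $z_0$. In type (A), let $S_1,S_2$ be the lengths of the two arcs between $z_0$ and $z_0'$. Up to admissible functions $S_i=\sum_{a\in I_i}T_a$, for disjoint non-empty sets of necks $I_1,I_2$. Then $\sigma=dh$, where $h$ is a smooth step function of $S_1-S_2$, respectively of $S_1/(S_1+S_2)$.

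In either case $h$ has uniformly bounded variation along each coordinate line, and so do its boundary values on the faces. Fubini's theorem therefore justifies two applications of Stokes' formula:
\[
\int d(dh\wedge\Xi)=-\int_\partial h\,d\Xi=\int_\partial dh\wedge\Xi-\int_{\partial\partial}h\,\Xi .
\]
Here $\partial\partial$ covers each corner of codimension two twice, with opposite orientations, and $h$ stands for the corresponding iterated limit. The two limits agree unless one neck lies in $I_1$ and the other in $I_2$. In that case they differ by one. These corners make up $Z$.
\end{proof}

\subsection{Connections}
Let $\nu$ be a closed form. Insert it at an extra interior point $w_2$, which is either always a bulk point or always free. This turns $\m$ into a Hochschild cochain $\CO(\nu)$, and $\phi_\eta$ into a functional $\phi_{\eta,\nu}$.

\begin{prop}\label{key}
For closed $\eta$ we have $u\phi_{\eta,\nu}\simeq\phi_{\eta\star\nu}-\phi_\eta\circ i\{\CO(\nu)\}$.
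\end{prop}

\begin{proof}
Define $G$ like $\phi_{\eta,\nu}$, with the extra factor $\pm\sigma$ in the integrand. It vanishes if $\al_j=1$ for some $j>0$, since $\sigma$ does not depend on $z_j$.

In $G(B\al)$ the point $z_0$ is free and carries the unit. The terms of $B\al$ place it successively in each gap between the letters of $\al$. Together they move it once around the boundary, so $\varphi$ makes one turn. By Proposition \ref{package}(4), we can fix the sign of $G$ so that
\[
G\circ B=-\phi_{\eta,\nu}.
\]

Now apply Lemma \ref{stokes}. On the faces which contribute, a branch not containing $w_2$ splits off. There $\sigma$ is the angle form of the remaining curve, with $z_0$ replaced by the node if it lies on the branch. These faces and the de Rham differential give $G\circ b$. By property (3), the three parts of a curve in $Z$ contribute $\phi_\eta$, $\m$ and $\CO(\nu)$. Writing $\Psi$ for the integral over $D$, we obtain
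\[
G\circ b=\Psi-\phi_\eta\circ b^{1,1}(\CO(\nu)).
\]
The signs are those of the boundary of the horocyclic locus, computed in \cite[\S4.8 and \S5]{Hug}.

Let $N$ be the integral of type (C$'$), with $\eta$ and $\nu$ on the sphere. By property (5), the face $s=0$ gives $\Psi$. On the face $s=1$ we first push forward along the root. This produces a closed form representing $\eta\star\nu$, and the face gives $\phi_{\eta\star\nu}$. Hence $N\circ b=\pm(\Psi-\phi_{\eta\star\nu})$. As in \eqref{killB} we have $N\circ B=0$, so $\Psi\simeq\phi_{\eta\star\nu}$. Finally, \eqref{killB} lets us replace $b^{1,1}$ by $i\{\cdot\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (T) and (E)]
Let $v$ be $\partial_{t_i}$ or $e\partial_e$. We claim that
\begin{equation}\label{deriv}
v(\m)=\CO(\nu)+[\m,\psi],\qquad v(\phi_\eta)=\phi_{\eta,\nu}+\phi_\eta\circ\mathcal L_\psi
\end{equation}
for constant $\eta$ and suitable $\nu$ and $\psi$.

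For $v=\partial_{t_i}$, take $\nu=\nu_i$ at a bulk point and $\psi=0$. The claim follows from the symmetry in the bulk points.

For $v=e\partial_e$, take $\nu=c$ at a free point. Let $\psi$ have length zero part $a_L+v(\bb_L)$, and length one part $x\mapsto r(x)x$ on chords. By property (4), inserting $c$ multiplies the contribution of a curve by $\int f^*c$, and inserting $a_L$ in all gaps multiplies it by $\int_\partial f^*a_L$. So \eqref{deriv} follows from \eqref{maslov}, except for constant discs and strips which become unstable when the new point is forgotten. Their only contributions are $c|_L+da_L$ and the graded commutator of $a_L$ with a form. Both vanish.

By \eqref{cartan} we have $u\phi_\eta\circ\mathcal L_\psi\simeq-\phi_\eta\circ i\{[\m,\psi]\}$. Together with Proposition \ref{key} and \eqref{deriv}, this gives
\[
u\,v(\phi_\eta)\simeq\phi_{\eta\star\nu}-\phi_\eta\circ i\{v(\m)\}.
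\]
For a cycle $\al$ we conclude that
\[
u\,v(\phi_\eta(\al))-\phi_{\eta\star\nu}(\al)=\phi_\eta(u\nabla_v\al).
\]
Since $\nu\star$ is self-adjoint, this says $u\nabla_v\OC^-(\al)=\OC^-(u\nabla_v\al)$, which proves (T). It also shows that $\OC^-$ commutes with $u\nabla_E$ up to chain homotopy. As $\OC^-$ commutes with $Gr$, part (E) follows from \eqref{qconn} on setting $e=1$.
\end{proof}

\begin{rem}\label{deRham}
One can instead insert $\gamma$ at free points, and use only forms on a single brane. Then only the types (D), (S), (C) and (C$'$) without punctures or bulk points occur. These have no Hamiltonian or inhomogeneous terms, so everything is defined over the Novikov ring. The Fukaya algebra is cyclic, because its output point is free. The proof above applies to any $\bb_L$, bounding or not, with $\psi=\partial_{t_i}\bb_L$ for $v=\partial_{t_i}$. This is \cite[Theorem 1.7]{Hug} for arbitrary $(X,L)$. If the unperturbed curves are regular, as in the homogeneous examples, one may take no perturbation and recover the operations of \cite{Hug}.
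\end{rem}

\subsection{Pairings}
\begin{proof}[Proof of Theorem \ref{main}, part (P)]
Set $e=1$. On bilinear functionals, sesquilinearity gives the differential $b+u(B\otimes1-1\otimes B)$, where $b$ is the tensor product differential. Define $G(\al,\al')$ as the integral of type (A), with $\al$ and $\al'$ on the two boundary circles and the factor $\sigma$.

Moving $z_0$ once around its circle changes $\varphi$ by one. Moving $z'_0$ once around its circle changes $\varphi$ by the same amount, since the two boundary orientations are opposite and $\varphi$ is a difference of angles. So $G\circ(B\otimes1)$ and $G\circ(1\otimes B)$ both equal the integral of type (A) without $\sigma$, with the same sign. Their difference vanishes.

Apply Lemma \ref{stokes}. The faces on which a branch splits off either circle give $G\circ b$, together with the de Rham differential. A curve in $Z$ consists of two curves of type (F), the output of each being an input of the other. One contains $z_0$ and the other contains $z'_0$. Summing over the two chords gives the supertrace \eqref{res} on the Floer complexes. On chains of $Fuk^t(X)$ the operator in \eqref{res} takes values in the Floer complexes, so this is $\langle\al,\al'\rangle_{res}$. Writing $\Psi$ for the integral over $D$, we get
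\[
\pm G\circ b=\Psi-\varepsilon_n\langle\cdot,\cdot\rangle_{res}.
\]
The relative sign is that of the two ends of the level set $\varphi=\frac12$, which is the sign of the usual Cardy relation \cite{GS}.

Let $N$ be the integral of type (A$'$). It is annihilated by both $B$-operators, as in \eqref{killB}. The face $s=0$ gives $\Psi$. On the face $s=1$, integration over $\zeta$ replaces the matching condition by a smooth closed form on $X\times X$, Poincar\'e dual to the diagonal. Write this form as $\sum\nu_i\boxtimes\nu^i+d\Theta$. The first summand gives $\sum\phi_{\nu_i}\otimes\phi_{\nu^i}=(\OC^-\cdot,\OC^-\cdot)_X$. The second gives $\pm N'\circ b$, where $N'$ is the integral of $\Theta$ over the product of two spaces of type (C). The functional $N'$ is also annihilated by both $B$-operators.

Hence a signed sum of $G$, $N$ and $N'$ is a chain homotopy between $(\OC^-\cdot,\OC^-\cdot)_X$ and $\varepsilon_n\langle\cdot,\cdot\rangle_{res}$.
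\end{proof}

\section{Analysis on the moduli spaces}\label{analysis}
We now prove Proposition \ref{package}. We use Gromov--Floer compactness, the monotonicity lemma, the similarity principle, and the gluing theorem for regular curves, all for domain-dependent data.

Cutting a curve at all boundary nodes and breaks divides it into \emph{blocks}. Each block has a type. Order the types as listed in Section \ref{moduli}, and within each item by the number of punctures plus twice the number of bulk points. A curve then has blocks of its own type or of finitely many earlier ones. If it has a block of its own type, all other blocks are strips or have type (D).

\subsection{Probes}
Fix a tame $J$ and an embedding of $X$ in Euclidean space. Let $\mathcal Y\to X$ be the bundle of $J$-antilinear endomorphisms. Choose a fibrewise open embedding $Y\mapsto J_Y$ into the bundle of tame complex structures, with $J_0=J$ and relatively compact image. We consider equations
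\begin{equation}\label{CR}
(df-X_K-V)^{0,1}=0\quad\text{with respect to }J_{Y(z,f(z))},
\end{equation}
where $V$ is a one-form with values in vector fields, supported on rigid components.

Let $\epsilon(f)=|df-X_K|^2d\mathrm{vol}$ and $\EE(f)=\int\epsilon(f)$. Uniform taming gives, for each type,
\begin{equation}\label{energy}
C^{-1}\EE(f)\leq\int f^*\omega+C+C\|V\|^2_{L^2}.
\end{equation}
The proof of the monotonicity lemma uses only the taming inequality. So there is $\hbar>0$, independent of $Y$, which bounds from below the energy of non-constant spheres with $K=V=0$. Likewise, for each type there is a lower bound $\delta>0$ for non-constant disc bubbles and strips.

For a given type, let $\RR^+$ be the compact moduli space of stabilised domains with two extra interior points $p,q$. Let $\mathcal C^+\to\RR^+$ be the universal curve. All data on these spaces are smooth and invariant under relabelling and automorphisms. A choice of $p,q$ on a curve gives a map from the curve to $\mathcal C^+$, along which we pull back such data. Write $\DD_r\subset\mathbb C$ for the closed disc of radius $r$.

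\begin{defi}
A \emph{probe} consists of a threshold $c_0\in\mathbb R$, a function $\rho<1$ on $\mathcal C^+$, and data of one of two kinds.
\begin{itemize}
\item A \emph{sheet probe} has an embedding $f_0:\DD_2\to X$, small transverse discs $N_0,N_1$ of codimension two through $f_0(0),f_0(1)$, and a section $Y$ of $\mathcal Y$ over $\mathcal C^+\times X$. Near the image of $\operatorname{supp}Y$ in $\RR^+$, it also has a family of embeddings $\iota$ of $\DD_4$ into the smooth interior of the fibres. We require $\iota(0)=p$, $\iota(1)=q$, and $|\iota^*X_K|<\frac14|df_0|$ on $\DD_2$. A \emph{label} on a curve $f$ is a pair $(p,q)$ of points at which $f$ meets $N_0,N_1$ transversely.
\item A \emph{domain probe} has complex functions $h_0,h_1$ on the universal stabilised domain, and a fibrewise one-form $V$ on $\mathcal C^+$ with values in vector fields on $X$. It is supported on rigid components, over the locus where $p,q$ are smooth points of rigid components at which $h_0,h_1$ are fibrewise submersive. A \emph{label} is a pair with $h_0(p)=h_1(q)=0$.
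\end{itemize}
The data $\rho$, $Y$ and $V$ vanish near the boundary, the punctures and the boundary nodes. Free points are forgotten before labels are determined.
\end{defi}

Fix a smooth function $\chi:\mathbb R\to[0,1]$ which is positive exactly on $(0,\infty)$. Fix a cut-off function $\rho_0$ supported in the interior of $\DD_4$ and equal to one on $\DD_3$. The \emph{weight} of a label $\ell$ of a sheet probe is
\begin{equation}\label{weight}
\chi_\ell(f)=\chi\Big(\int\rho\,\epsilon(f)-c_0\Big)\,
\chi\Big(\frac\hbar2-\int(\rho_0\circ\iota^{-1})\,\epsilon(f)\Big)\,
\chi\Big(c_1'-\|f\circ\iota-f_0\|^2_{W^{3,2}(\DD_2)}\Big).
\end{equation}
Here $c_1'>0$ is a small constant depending on $f_0$, so that the last factor forces $f\circ\iota$ to be $C^1$-close to $f_0$. The middle factor excludes non-constant sphere bubbles over $\iota(\DD_3)$. For a domain probe the weight is the first factor alone. A label is \emph{active} if its weight is non-zero. This requires $\EE(f)>c_0$.

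A \emph{perturbation} for a type is a set of probes, finitely many below each threshold, such that $\sum_\ell\|V_\ell\|_{L^2}$ is bounded uniformly over all domains. A \emph{solution} is a stable map $f$, with a number $\xi_\ell\in[-1,1]$ for each label, which satisfies \eqref{CR} for
\begin{equation}\label{terms}
Y=\sum_\ell\xi_\ell\,\chi_\ell(f)\,Y_\ell,\qquad V=\sum_\ell\xi_\ell\,\chi_\ell(f)\,V_\ell .
\end{equation}
Each label has its own variable. In particular, the sheets of a multiple cover are perturbed independently.

Perturbations for the various types are \emph{coherent} if every probe for a block also occurs for the whole type, with the following restriction. Over a domain with several blocks, a probe vanishes unless $p,q$ lie in one block. It is then the corresponding probe of that block, extended by zero, or zero if there is none. In (C$'$) and (A$'$) we also require the probes to restrict to those of the joined domain at $s=0$, and to those of the halves at $s=1$. Thus \eqref{terms} on each block depends only on that block and its own variables.

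\subsection{Compactness and charts}
\begin{lem}\label{compact}
A sequence of solutions of bounded energy has a subsequence converging to a solution $f$. Its active labels converge to distinct labels of $f$, their weights converge, and every active label of $f$ is such a limit.
\end{lem}

\begin{proof}
Only finitely many probes can be active. A domain probe has boundedly many non-zero terms, by compactness of its support.

Let $(p,q)$ be an active label of a sheet probe, and let $O$ be a small ball around $f_0(0)$. Since $f\circ\iota$ is $C^1$-close to $f_0$, the component of $f^{-1}(O)$ through $p$ lies over $\iota(\DD_2)$ and contains no other point of $f^{-1}(N_0)$. The bound on $\iota^*X_K$ gives it a definite amount of energy. Different points $p$ give disjoint components, and the same holds for $q$. So the number of active labels is bounded.

Mark all their points. After passing to a subsequence, the marked domains and the numbers $\xi_\ell$ and $\chi_\ell$ converge. The coefficients \eqref{terms} then converge smoothly on the universal curve. Gromov--Floer compactness gives a limit $f$ which solves the limiting equation, and the energy measures converge.

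The middle factor of \eqref{weight} prevents bubbling near $\iota(\DD_2)$, so the maps converge smoothly there. Hence labels converge to transverse intersections, which are distinct, and the weights converge to their values at $f$. Conversely, an active label of $f$ persists along the sequence by transversality, and is eventually active. So the limiting equation is the equation of $f$.
\end{proof}

We recall the gluing theorem, see \cite[Chapter 7]{FOOO} and \cite[Appendices B and C]{Pa}. Let $\Sigma_r$, $r\in U$, be a local universal family of stable marked domains. Suppose that the coefficients of \eqref{CR} depend smoothly on the point of the universal curve and on a finite-dimensional parameter $y$, and that it is Floer's equation near punctures and breaks. Suppose that the linearisation in $(y,f)$ at a solution is onto, with kernel of dimension $k$. Let $\Pi$ be an $\mathbb R^k$-valued function of $y$ and of finitely many values of $f$, whose derivative is invertible on this kernel. Then $(r,\Pi)$ identifies the nearby solutions with an open subset of $U\times\mathbb R^k$.

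\begin{lem}\label{adm}
In this chart the following are admissible: $y$, the restriction of $f$ to a compact set away from the nodes, the evaluation maps, and the weighted energies in \eqref{weight}.
\end{lem}

\begin{proof}
For fixed $J$ and restrictions to compact sets, this is the estimate of \cite{FOOOexp}. We give an argument which covers our case.

The gluing theorem is proved in Sobolev norms with a small exponential weight on the necks. In these norms the derivatives of the Cauchy--Riemann map are bounded uniformly in the $T_a$. Its linearisation, together with $d\Pi$, has a uniformly bounded inverse. Realise bounded changes of $T_a$ and $\theta_a$ by changing the complex structure on a segment of fixed length in the middle of the neck. The implicit function theorem then bounds all derivatives of $(y,f)$ uniformly. The same follows for each function $F$ in the statement.

On the middle segment, $df-X_K$ and the variation of the coefficients are exponentially small in $T_a$, at a rate exceeding the weight. So the derivative of the equation in $T_a$ or $\theta_a$ is exponentially small. The same then holds for $F'=\partial_{T_a}F$ and $F'=\partial_{\theta_a}F$. The interpolation inequality $\|F'\|_{C^j}^2\leq C_j\|F'\|_{C^0}\|F'\|_{C^{2j}}$, on coordinate cubes of fixed size, gives exponential decay of all derivatives of $F'$.
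\end{proof}

Now let $f$ be a solution. By Lemma \ref{compact}, the non-zero terms \eqref{terms} for nearby solutions come from the continuations of a finite set $I$ of labels of $f$. Stabilise the domain by adding points at which $f$ meets local transversals. Let $y$ consist of the positions of the labels in $I$, an amplitude $y_\ell$ replacing each $\xi_\ell\chi_\ell$, and auxiliary inhomogeneous terms which make the linearisation onto. In the resulting chart, times $[-1,1]^I$, the solutions are cut out by finitely many equations:
\begin{itemize}
\item the incidence conditions for the labels and the added points;
\item the vanishing of the auxiliary terms;
\item $y_\ell=\xi_\ell\chi_\ell(f)$ for $\ell\in I$.
\end{itemize}
In type (A$'$) we add the variable $\zeta$ and the matching condition. These equations are admissible by Lemma \ref{adm}. For the last factor of \eqref{weight}, apply that lemma before adding free interior points; forgetful maps preserve admissibility.

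Call a solution \emph{regular} if the full equation is linearly surjective, when we vary $f$, $\xi$, $\zeta$ and the domain within its stratum. In types (D) and (S) we also require the evaluation map of Proposition \ref{package}(3) to be submersive. Equivalently, the finitely many equations above, together with this evaluation map, are submersive on the stratum. So regularity is an open condition. Near a regular solution the zero set is a manifold with corners, with coordinates as in Section \ref{moduli}. Coordinate changes are admissible by Lemma \ref{adm}, and alter $T_a$ and $\theta_a$ by admissible functions.

A solution whose blocks are regular is regular. Indeed, the blocks have disjoint sets of variables and breaks impose no conditions. The blocks of type (D) form trees. These can be attached one at a time, using that evaluation at the attaching point is submersive. For a curve of type (D), start from the block containing the chosen free point.

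\subsection{Transversality}
\begin{prop}\label{exist}
There are coherent perturbations for all types such that every solution is regular.
\end{prop}

\begin{proof}
We use induction on the type. It suffices to consider curves with one free point on each boundary circle without punctures, and no others.

\emph{Step 1: extension.} Coherence prescribes each earlier probe on the faces of $\RR^+$, compatibly at the corners. Smooth functions, sections and families of maps which are given compatibly on the faces of a manifold with corners extend to a neighbourhood, and this can be done equivariantly. The conditions on $\rho$, $\iota$ and $h_i$ are open. So we extend the data and cut off $Y$ or $V$ close to its prescribed support, keeping $c_0$, $f_0$ and the $N_i$.

By cutting off closely enough, the supremum of $\sum_\ell\|V_\ell\|_{L^2}$ for the $j$th domain probe exceeds its supremum on the faces by at most $2^{-j}$. Finitely many earlier types occur, so the result is a perturbation.

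\emph{Step 2: spanning a cokernel.} Let $f$ be a solution with one block, with $0<s<1$ if there is a parameter $s$. Let $c_0<\EE(f)$. We claim that there are finitely many new probes with threshold $c_0$, supported away from the faces of $\RR^+$, which make $f$ regular when their variables are set to zero.

Choose $\rho$ close to one outside a thin neighbourhood of the boundary and the punctures, so that $\int\rho\,\epsilon(f)>c_0$. On a rigid component, choose generic points $p,q$. Domain probes with this label realise every variation of the equation which is compactly supported in the smooth interior of the component.

Next take a non-rigid component of positive energy. There $V=0$, and $K$ is zero or can be removed by a Hamiltonian gauge transformation. By the similarity principle, $df-X_K$ has isolated zeros. Since $K$ vanishes on non-rigid spheres and near the boundary, there is a small disc $\iota(\DD_4)$ on which $K=0$, the map $f$ is an embedding, and the energy is less than $\hbar/2$. Put $f_0=f\circ\iota$. Sheet probes with this label realise every variation compactly supported in the smooth interior of the component away from the zeros of $df-X_K$.

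In both cases an automorphism fixing $p,q$ fixes their component pointwise, so invariance is no restriction. The variations obtained are $L^p$-dense on these components.

The linearised equation has closed image of finite codimension. The terms coming from derivatives of the weights take values on the components just treated, and the values of a section at the nodes of these components are arbitrary. It thus remains to check surjectivity on each connected union of non-rigid components of energy zero. The possibilities are as follows.
\begin{itemize}
\item A tree of constant spheres with at most one constant disc. The operator is onto, and its kernel evaluates onto $TX$ or $TL$.
\item A constant strip or bare annulus on a chord, with constant spheres attached. It is regular because the chord is non-degenerate: the index is zero, and the energy identity excludes a kernel.
\item Both discs of a nodal bare annulus, joined through constant spheres. In type (A), non-degeneracy of the chord makes the matching condition transverse. In type (A$'$) the variable $\zeta$ does so, as $s>0$.
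\end{itemize}
This proves the claim.

\emph{Step 3: induction on energy.} Let $j\geq0$, and suppose that all solutions with $\EE\leq(j-1)\delta$ are regular. The irregular solutions with $\EE\leq j\delta$ form a compact set. Each has an irregular block of the current type, whose energy exceeds $(j-1)\delta$. There is no energy left for a disc bubble or a strip, so it has only one block. It does not lie over $s=0$ or $s=1$. Indeed, the first face consists of strata of an earlier type, and the second is a transverse fibre product.

By Step 2 and openness, finitely many new probes with threshold $(j-1)\delta$ make all these solutions regular when the new variables vanish. By Lemma \ref{compact} and openness, all solutions with $\EE\leq j\delta$ are regular when the new variables are sufficiently small. Rescale the new $Y$ and $V$ so that this holds on the whole range $[-1,1]$, and so that they add at most $2^{-j}$ to $\sum\|V_\ell\|_{L^2}$.

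The new probes vanish near the faces, so coherence is preserved. They are inactive for $\EE\leq(j-1)\delta$, where their weights vanish to infinite order. Hence the solutions and their linearisations at any given energy are eventually unchanged, and the union over all $j$ is the required perturbation.
\end{proof}

\subsection{Integration}
\begin{proof}[Proof of Proposition \ref{package}]
Use the perturbations of Proposition \ref{exist}. By \eqref{energy} and Lemma \ref{compact}, the maps $f$ which underlie solutions with $\int f^*\omega\leq C$ form a compact space. This gives (2).

Cover the space for a given class by finitely many small neighbourhoods. For each there is a finite set of labels $I_j$, a finite automorphism group $\Gamma_j$, and a manifold with corners $M_j$ of pairs $(f,\xi)$ with $\xi\in(-1,1)^{I_j}$. The moduli of the stabilised domain and the values of $f$ at non-nodal points are admissible and separate points. Bump functions in finitely many of them therefore give an admissible partition of unity $\lambda_j$ which depends only on $f$.

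Fix a bump function $\varrho$ on $(-1,1)$ of integral one, and define
\[
\int_\MM\Xi=\sum_j\frac1{|\Gamma_j|}\int_{M_j}\lambda_j\,\Xi\wedge\bigwedge_{\ell\in I_j}\varrho(\xi_\ell)\,d\xi_\ell .
\]
We orient $M_j$ by the usual determinant line, followed by $\mathbb R^{I_j}$. The integral is then independent of the ordering of $I_j$. Push-forwards along submersive evaluation maps are defined by the same formula.

Adding an inactive label to $I_j$ multiplies $M_j$ by an interval and leaves the integral unchanged. On an overlap, two charts agree after adding such labels. So the definition is independent of the cover, and the terms involving $d\lambda_j$ in Stokes' formula cancel. This proves (1).

On a face, coherence splits the labels into those of the parts. Both the chart and the form $\bigwedge\varrho\,d\xi_\ell$ are then products, fibred over the matching conditions. Together with regularity this gives (3) and (5).

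The equation is invariant under relabelling and does not involve the free points. Charts and partitions of unity can therefore be pulled back under forgetful maps. Over the open stratum these are the usual fibrations, and the other strata have measure zero. Changing $J$ has no effect on components of energy zero. This gives (4).

Finally, fix a class in type (S). The proof of Proposition \ref{exist}, with a parameter in $[0,1]$, joins any two regular perturbations by a cobordism. We may thus take the perturbation to be arbitrarily small. It is then a continuous family of perturbations of Kuranishi charts for the $J$-holomorphic stable spheres, and the usual cobordism argument identifies its integrals with the Gromov--Witten invariants \cite{FO,Fu}.
\end{proof}

\section{Applications of Theorem \ref{main}}\label{app}
\begin{proof}[Proof of Corollary \ref{iso}]
We argue as in \cite{GS}. Both complexes are complete for the $(u,t)$-adic filtration, and $\OC^-$ is a quasi-isomorphism on the associated graded complexes. Hence it is a quasi-isomorphism. By Theorem \ref{main} it identifies the connections and pairings. In particular the source is free of finite rank, and its pairing is non-degenerate.
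\end{proof}

\begin{proof}[Proof of Corollary \ref{eigen}]
The chain homotopy proving (E) specialises to $t=0$. Let $\mathcal H=HC^-_*(Fuk(X)_w)$. By \eqref{can}, the operator $u^2\nabla_{\partial_u}$ acts modulo $u$ as $\frac12b^{1,1}(\m')$. This is $w$ plus an operator which shortens Hochschild chains. So $u^2\nabla_{\partial_u}-w$ is locally nilpotent on $\mathcal H/u\mathcal H\subset HH_*(Fuk(X)_w)$.

Let $F$ be the component of $\OC^-$ in $QH^*(X)[[u]]_{w'}$, with $w'\neq w$. If $F\neq0$, write $F=u^kF'$ with $F'$ non-zero modulo $u$. By (E), $F'$ commutes with $u^2\nabla_{\partial_u}-w$ modulo $u$. This operator is locally nilpotent on the source and invertible on the target, a contradiction.

For the second assertion we must show that the images for different $w$ are orthogonal. At $t=0$ they lie in different summands. These are orthogonal, since the leading coefficient in $u$ of the pairing between them would intertwine two operators with no common eigenvalue. By (T) and flatness of $(\cdot,\cdot)_X$, each Taylor coefficient in $t$ of $(\OC^-\al,\OC^-\al')_X$ is, up to a power of $u$, a linear combination of such pairings at $t=0$. So all of them vanish.
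\end{proof}

\end{document}
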